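# The Colliot-Thélène–Panin conjecture on parabolic subgroups over unramified regular rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a reductive group scheme over an unramified regular local ring has a parabolic subgroup of a given type as soon as its generic fiber does. This includes all regular local rings containing a field. There is no restriction on the group, the type, the characteristic or the residue field. We deduce the result from a statement about smooth schemes over an arbitrary base ring. That statement also gives the conjecture for excellent rings that are geometrically regular over a two-dimensional regular ring.

## 1. Introduction

Let $G$ be a reductive group scheme over a ring $R$. We call the scheme $\mathcal P$ of parabolic subgroups of $G$ of a fixed type a *flag scheme*. Examples are smooth quadrics, generalized Severi–Brauer schemes, and the quotients $E/P$, where $E$ is a $G$-torsor and $P\subset G$ is parabolic.

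**Conjecture (Colliot-Thélène, Panin).** If $R$ is a regular local ring with fraction field $K$ and $\mathcal P$ is a flag scheme over $R$ with $\mathcal P(K)\neq\emptyset$, then $\mathcal P(R)\ne\emptyset$.

The question was raised for quadrics in [CT]. For the general form see [Ce, §9] and [PG, Conjecture 1.7].

### Previous results

- **Quadrics.** Panin [Pa] treated rings containing $\mathbb Q$. Panin and Pimenov [PP] treated rings containing a field and having infinite residue fields. With $2$ invertible, Panin and Gaidai-Turlov [PG] proved the unramified case, and Tursunbaev [Tu] then treated all regular semilocal domains.
- **Generalized Severi–Brauer schemes.** Ojanguren [Oj] treated rings containing $\mathbb Q$.
- **Exceptional groups.** Panin and Petrov [PPe] settled many types, for rings containing an infinite field of characteristic $\ne2$.
- **Borel subgroups.** This case is due to Česnavičius [Ce] in equal characteristic. For unramified rings it is due to Liu [Li], who deduced it from his proof of the unramified Grothendieck–Serre conjecture.

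As noted in [PG] (November 2026), the general conjecture was open even for local rings of smooth varieties over a field.

### New results

A homomorphism of Noetherian rings is *regular* if it is flat with geometrically regular fibers.

**Theorem A.** *Let $R$ be a regular semilocal domain with fraction field $K$. Suppose that there is a regular homomorphism $\Lambda\to R$, where $\Lambda$ is a regular ring, and that either*

1. *$\dim\Lambda\le1$, or*
2. *$\dim\Lambda\le 2$ and $R$ is excellent.*

*Then every flag scheme over $R$ that has a $K$-point has an $R$-point.*

Case (1) covers every regular semilocal domain containing a field: take $\Lambda$ to be the prime field. With $\Lambda=\mathbb Z$, it covers every regular local ring $(R,\mathfrak m)$ of mixed characteristic $(0,p)$ with $p\notin\mathfrak m^2$. So **the conjecture holds for all unramified regular local rings**.

Case (2) adds ramified rings of arbitrarily large dimension, such as the local rings of $\mathbb Z_{(p)}[x,y,z_1,\dots,z_n]/(xy-p)$. We do not prove the conjecture for all ramified rings.

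Both cases follow from a theorem with no regularity assumption on the base.

**Theorem B.** *Let $\Lambda$ be any ring, and let $R$ be a semilocal ring that is a filtered colimit of smooth $\Lambda$-algebras. Let $g\in R$ satisfy $g\notin\lambda R_{\mathfrak m}$ for every maximal ideal $\mathfrak m\subset R$, where $\lambda\subset\Lambda$ is the preimage of $\mathfrak m$. Then every flag scheme over $R$ that has an $R[1/g]$-point has an $R$-point.*

Section 8 gives consequences for Tits indices, quadratic forms (also when $2$ is not invertible), and ramified cases of the Grothendieck–Serre conjecture.

### Method

We start from the idea of Stavrova's paper [St] on non-stable $K_1$-functors. Following Panin, she makes the group constant along a smooth family and places the bad divisor in a Nisnevich square [St, Theorem 3.1]. She then patches, using the fact that elements generated by unipotent radicals factor across such a square [St, Lemma 2.7].

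That argument proves that a given object is trivial. We have to construct an object, and we do so by Noetherian induction on closed subschemes $\operatorname{Spec}A\subset\operatorname{Spec}R$. At each step we have one parabolic subgroup over $A[1/g]$ and another over an étale neighborhood of $V(g)$. They are conjugate by a unipotent element, but only away from a further divisor, and the neighborhood need not be a Nisnevich neighborhood of that divisor.

To correct this, we move the first parabolic subgroup in a smooth family and take a slice on which the divisor does fit into a Nisnevich square (Section 4). The move is $g$-adically small, so an integral element of $G$ undoes it (Section 5).

Lemma 1 is a form of Quillen's dilation trick [Qu]. The use of Zariski's Main Theorem in Lemma 3 is related to the re-embedding lemmas of Česnavičius and Fedorov [CF, §2]. The proofs of Theorems A and B use no case of the Grothendieck–Serre conjecture.

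## 2. Standard facts

We write $A_g=A[1/g]$, and $X_g$ for the locus where a function $g$ on a scheme $X$ is invertible. For a finite subset $S$ of an affine scheme $X$, we write $\mathcal O_{X,S}$ for the semilocal ring at $S$.

Let $G$ be a reductive group over a scheme $X$. The types of its parabolic subgroups are the sections of a finite étale $X$-scheme. The flag scheme $\mathcal P$ of a given type is smooth and projective over $X$, with geometrically integral fibers [SGA3, XXVI, §3]. It does not change when $G$ is replaced by its adjoint group. We write $U_Q$ for the unipotent radical of a parabolic subgroup $Q$.

**(F1)** Over an affine base, every parabolic subgroup has an opposite. Over any base, being opposite is an open condition on a pair of parabolic subgroups, and the parabolic subgroups opposite to $Q$ form a $U_Q$-torsor under conjugation [SGA3, XXVI, §4.3].

**(F2)** Over an affine base, $U_Q$ is isomorphic as a scheme to a vector bundle [SGA3, XXVI, 2.5].

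**(F3)** Let $A$ be semilocal, let $P\in\mathcal P(A)$, and let $Q$ be opposite to $P$. Every element of $\mathcal P(A)$ is conjugate to $P$ by an element of $U_P(A)U_Q(A)$ [SGA3, XXVI, 5.2]. Applying this over $A/J$ and using (F2), we see that *if $\mathcal P(A)\neq\emptyset$, then $\mathcal P(A)\to\mathcal P(A/J)$ is surjective for every ideal $J$.*

**(F4)** The scheme of isomorphisms between two semisimple group schemes is smooth and affine over the base [SGA3, XXIV, §1].

**(F5)** Let $A\to A'$ be a flat map of Noetherian rings, and let $f\in A$ be such that $A/fA\to A'/fA'$ is an isomorphism. Then
$$\mathcal P(A)=\mathcal P(A')\times_{\mathcal P(A'_f)}\mathcal P(A_f).$$
This is formal patching [MB]. Since $\mathcal P$ is projective, it also follows from patching of modules [SP, Tag 05ES].

**(F6)** (Popescu) A regular homomorphism of Noetherian rings is a filtered colimit of smooth homomorphisms [SP, Tag 07GC].

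## 3. Dilation and patching

**Lemma 1.** *Let $A$ be a ring, $g\in A$, and $G$ an affine $A$-group of finite type. Let $Z$ be an affine $A$-scheme with a section $\delta$. Let $\Omega\subset Z\times_AA_g$ be an open containing $\delta(\operatorname{Spec}A_g)$, and let $\varphi\colon\Omega\to G$ be an $A$-morphism with $\varphi\circ\delta=1$.*

*There is an $N\ge1$ with the following property. Let $A'$ be an $A$-algebra in which $g$ is a nonzerodivisor lying in the Jacobson radical, and let $z\in Z(A')$ be congruent to $\delta$ modulo $g^N$. Then $z$ maps $\operatorname{Spec}A'_g$ into $\Omega$, and $\varphi(z)\in G(A'_g)$ lies in $G(A')$.*

*Proof.* Write $Z=\operatorname{Spec}C$, and let $\mathfrak i\subset C$ be the ideal of $\delta$. The complement of $\Omega$ in $\operatorname{Spec}C_g$ is disjoint from $V(\mathfrak iC_g)$. So its ideal contains an element $e=1+c/g^m$ with $c\in\mathfrak i$, and $\operatorname{Spec}C_g[1/e]\subset\Omega$.

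Choose finitely many $A$-algebra generators $x_j$ of $\mathcal O(G)$ that vanish on the identity section. The functions $\varphi^*x_j\in C_g[1/e]$ vanish along $\delta$. After enlarging $m$ and adjusting $c$, we can therefore write
$$\varphi^*x_j=\frac{c_j}{g^me^l},\qquad c_j\in\mathfrak i .$$

Take $N=m+1$. For $z$ as in the statement, $z^*\mathfrak i\subset g^{m+1}A'$. Hence $z^*e\in1+gA'$ is a unit of $A'$, and $z^*\varphi^*x_j\in gA'$ for all $j$. ∎

The next lemma is the form of unipotent factorization that we need.

**Lemma 2.** *Let $A\to A'$ be a flat map of Noetherian rings. Let $f\in A$ be a nonzerodivisor that lies in the Jacobson radical of $A'$ and satisfies $A/fA\cong A'/fA'$. Let $\mathcal P$ be a flag scheme of a reductive $A$-group $G$, let $P\in\mathcal P(A_f)$, and let $Q\subset G_{A_f}$ be opposite to $P$.*

*If some $P'\in\mathcal P(A')$ is opposite to $Q$ over $A'_f$, then $\mathcal P(A)\ne\emptyset$.*

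*Proof.* By (F2), there is a morphism $\psi\colon\mathbb A^m_{A_f}\to U_Q$ that has a section. By (F1), there is a $v\in(A'_f)^m$ with
$$P'=\psi(v)P\psi(v)^{-1}\quad\text{over }A'_f .$$

Apply Lemma 1 over the base ring $A'$, with the element $f$, to the zero section of $\mathbb A^m_{A'}$ and to
$$\varphi(z)=\psi(v+z)\psi(v)^{-1}.$$
We obtain an $N$ such that $\varphi(z)\in G(A')$ for all $z\in(f^NA')^m$.

Since $A'=A+f^jA'$ for all $j$, we have $A'_f=A_f+f^NA'$. So we can choose $z\in(f^NA')^m$ such that $v+z$ is the image of some $w\in(A_f)^m$. The points
$$\varphi(z)P'\varphi(z)^{-1}\in\mathcal P(A')\qquad\text{and}\qquad\psi(w)P\psi(w)^{-1}\in\mathcal P(A_f)$$
agree over $A'_f$. They patch by (F5). ∎

## 4. A slice that produces a Nisnevich square

**Lemma 3.** *Let $A$ be a Noetherian semilocal ring and $b\in A$ a nonunit. Let $Y$ be a smooth quasi-projective $A$-scheme of pure relative dimension $n$. Let $V\subset Y$ be an open that is dense in every closed fiber, and let $y_0\in Y(A/bA)$.*

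*Then there are a flat Noetherian $A$-algebra $A'$ with $b$ in its Jacobson radical, an element $f\in bA$, and a point $y\in Y(A')$ such that*

- *(a) $A/fA\to A'/fA'$ is an isomorphism;*
- *(b) $y\equiv y_0$ modulo $b$;*
- *(c) $y$ maps $\operatorname{Spec}A'_f$ into $V$.*

*Proof.* Replacing $(Y,V,y_0)$ by $(Y\times\mathbb A^1,V\times\mathbb A^1,(y_0,0))$, we may assume that $n\geq1$.

Let $\mathfrak m_1,\dots,\mathfrak m_r$ be the maximal ideals of $A$ containing $b$. Put $k_i=A/\mathfrak m_i$ and $y_i=y_0(\mathfrak m_i)$. The points $y_i$ lie in an affine open of $Y$. Let $O$ be its semilocal ring at these points. The point $y_0$ gives a surjection $O\to A/bA$. Its kernel $\mathfrak a$ contains $b$ and lies in the Jacobson radical of $O$.

The ring $O_i=O/\mathfrak m_iO$ is the local ring of $Y_{k_i}$ at the rational point $y_i$. It is regular of dimension $n$, with residue field $k_i$. Let $\mathfrak n_i$ be its maximal ideal. By the Chinese remainder theorem, $O\to\prod O_i$ is surjective, and it maps $\mathfrak a$ onto $\prod\mathfrak n_i$.

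*Step 1: the first $n-1$ equations.* Let $\mathfrak h\subset O$ be the ideal of $Y\setminus V$. Since $V$ is dense in the closed fibers and $n\ge1$, the ideal $\mathfrak h\mathfrak a^2$ lies in none of the primes $\mathfrak m_iO$. Choose $h\in\mathfrak h\mathfrak a^2$ with nonzero image in every $O_i$.

In a regular local ring $(O',\mathfrak n')$ of dimension $\geq2$, a given nonzero element stays nonzero modulo a suitable $s\in\mathfrak n'\setminus\mathfrak n'^2$. Indeed, by prime avoidance we can take $s$ outside the finitely many height one primes containing that element.

Apply this repeatedly in each $O_i$ and lift to $\mathfrak a$. We obtain $t_1,\dots,t_n\in\mathfrak a$ that form a regular system of parameters in each $O_i$, and such that $h$ is nonzero in each discrete valuation ring $O_i/(t_1,\dots,t_{n-1})$.

*Step 2: the last equation.* Put
$$D=O/(h,t_1,\dots,t_{n-1}),\qquad D_i=D/\mathfrak m_iD .$$
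Each $D_i$ is finite over $k_i$. So $D$ is the semilocalization of a finite type $A$-algebra at points where that algebra is quasi-finite. By Zariski's Main Theorem, $D$ is the semilocalization of a finite $A$-algebra $\bar D$ at maximal ideals $\mathfrak q_1,\dots,\mathfrak q_r$, which correspond to $y_1,\dots,y_r$. Let $\mathfrak q'_1,\dots,\mathfrak q'_s$ be the other maximal ideals of $\bar D$.

Let $\bar{\mathfrak a}$ be the kernel of the surjection $\bar D\to D\to A/bA$. Then $\bar{\mathfrak a}D=\mathfrak aD$. The only maximal ideals containing $\bar{\mathfrak a}$ are the $\mathfrak q_i$, because $A/bA$ has exactly $r$ maximal ideals.

Each $D_i$ is a local factor of the Artinian ring $\bar D/\mathfrak m_i\bar D$. By the Chinese remainder theorem, the map
$$\bar D\longrightarrow\prod_iD_i\times\prod_j\bar D/\mathfrak q'_j$$
is surjective. It maps $\bar{\mathfrak a}$ onto $\prod_i\mathfrak n_iD_i\times\prod_j\bar D/\mathfrak q'_j$. Choose $\tau\in\bar{\mathfrak a}$ that maps to $t_n$ in every $D_i$ and to $1$ in every $\bar D/\mathfrak q'_j$. Lift the image of $\tau$ in $\mathfrak aD$ to an element $t\in\mathfrak a$.

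In $O_i$ we have $t\equiv t_n$ modulo $(h,t_1,\dots,t_{n-1})$, and $h\in\mathfrak n_i^2$. So $t_1,\dots,t_{n-1},t$ is again a regular system of parameters of $O_i$. Define
$$A'=O/(t_1,\dots,t_{n-1},t),$$
and let $y\in Y(A')$ be the tautological point.

By the slicing criterion [Ma, Corollary to Theorem 22.5], $A'$ is flat over $A$. Its maximal ideals are the $\mathfrak m_iA'$, and $A'/\mathfrak m_iA'=k_i$. In particular, $b$ lies in its Jacobson radical, and $\mathfrak mA'=A'$ for every other maximal ideal $\mathfrak m$ of $A$.

Since $\tau$ lies in no $\mathfrak q'_j$, we have
$$A'/hA'=D/\tau D=\bar D/\tau\bar D .$$
This ring is finite over $A$. The map $A\to A'/hA'$ is surjective modulo every maximal ideal of $A$, so it is surjective by Nakayama's lemma. Let $J$ be its kernel. Since $h\in\mathfrak a$, the map $A'\to A/bA$ induced by $y_0$ factors through $A'/hA'=A/J$. Hence $J\subset bA$.

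*Step 3: the square.* We claim that for any ideal $I\subset bA$, an $A$-algebra map $A'\to A/I$ has kernel $IA'$.

Indeed, such a map gives a decomposition of $A$-modules $A'/IA'=A/I\oplus\mathfrak k$, where $\mathfrak k$ is the kernel of $A'/IA'\to A/I$. Tensoring with $k_i$ gives $\mathfrak k/\mathfrak m_i\mathfrak k=0$ for all $i$. Since $\mathfrak k$ is a finite $A'$-module, Nakayama's lemma gives $\mathfrak k=0$.

The claim for $I=bA$ gives (b). The claim for $I=J$ gives $JA'=hA'$. By flatness, $J\otimes_Ak_i=JA'\otimes_{A'}k_i$, which has dimension at most $1$. At every other maximal ideal $\mathfrak m$ we have $J_{\mathfrak m}=A_{\mathfrak m}$. Since $A$ is semilocal, $J=fA$ for some $f\in bA$.

Thus $fA'=hA'$ and $A/fA=A'/fA'$, which is (a). Finally, $h\in\mathfrak h$ is invertible in $A'_f$, which gives (c). ∎

## 5. The inductive step

**Proposition 4.** *Let $X$ be a smooth affine scheme over a Noetherian ring $\Lambda$, let $\mathcal P$ be a flag scheme over $X$, and let $g\in\mathcal O(X)$ be such that $\mathcal P(X_g)\neq\emptyset$. Let $A$ be a Noetherian semilocal domain with a morphism $a\colon\operatorname{Spec}A\to X$. Assume that $X_g$ is dense in the fiber $X_\lambda$ whenever $\lambda\in\operatorname{Spec}\Lambda$ is the image of a closed point of $\operatorname{Spec}A$.*

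*If $\mathcal P(A/gA)\ne\emptyset$, then $\mathcal P(A)\neq\emptyset$.*

*Proof.* We may assume that the image of $g$ in $A$ is neither zero nor a unit. Let $G$ be an adjoint $X$-group of which $\mathcal P$ is a flag scheme. Choose $P\in\mathcal P(X_g)$ and an opposite $Q$. Put $G_A=a^*G$ and $\mathcal P_A=a^*\mathcal P$, and let $P_a,Q_a$ be the pullbacks of $P,Q$ to $A_g$.

*Step 1: moving $Q$.* On $\operatorname{Spec}A\times_\Lambda X$ we have the two groups $\mathrm{pr}_2^*G$ and $\mathrm{pr}_1^*G_A$. They coincide along the graph of $a$. So the identity defines an $A$-point $\delta$ of
$$\operatorname{Isom}(\mathrm{pr}_2^*G,\ \mathrm{pr}_1^*G_A).$$
Let $Z$ be the connected component of this scheme containing $\delta$. By (F4), $Z$ is smooth and affine over $\operatorname{Spec}A\times_\Lambda X$, hence over $A$. It carries a morphism $q\colon Z\to X$ and an isomorphism
$$\iota\colon q^*G\xrightarrow{\ \sim\ }G_A\times_AZ,\qquad\text{with}\quad q\circ\delta=a,\quad\delta^*\iota=\mathrm{id}.$$

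The isomorphism $\iota$ identifies $q^*\mathcal P$ with $\mathcal P_A\times_AZ$. Indeed, the two types are sections of a finite étale scheme over the connected scheme $Z$, and they agree along $\delta$.

Over $Z^\circ=q^{-1}(X_g)$ we obtain opposite parabolic subgroups
$$\widetilde P=\iota(q^*P),\qquad\widetilde Q=\iota(q^*Q)$$
of the constant group $G_A\times_AZ^\circ$. Along $\delta(\operatorname{Spec}A_g)$ they restrict to $P_a$ and $Q_a$.

If $k$ is the residue field of a closed point of $\operatorname{Spec}A$ lying over $\lambda$, then $Z_k\to X_\lambda$ is flat. It therefore sends generic points to generic points. Hence $Z^\circ$ is dense in every closed fiber of $Z$ over $A$.

*Step 2: small moves can be undone.* Let $\Omega\subset Z^\circ\times_AA_g$ be the open where $\widetilde Q$ is opposite to $P_a$. It contains $\delta(\operatorname{Spec}A_g)$. By (F1), there is a unique morphism $\varphi\colon\Omega\to U_{P_a}$ with
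$$\widetilde Q=\varphi\,Q_a\,\varphi^{-1}\quad\text{over }\Omega .$$
By uniqueness, $\varphi\circ\delta=1$. Let $N$ be the integer that Lemma 1 provides for $(Z,\delta,\Omega,\varphi)$ and the group $G_A$.

*Step 3: slicing.* Put $Y=Z\times_A\mathcal P_A$. It is smooth and quasi-projective over $A$. It is connected, so it has pure relative dimension. Let $V\subset Z^\circ\times_A\mathcal P_A$ be the open where the tautological parabolic subgroup is opposite to $\widetilde Q$.

The fibers of $Y\to Z$ are irreducible. Over each point of $Z^\circ$, the fiber meets $V$, namely in the point $\widetilde P$. By Step 1, $V$ is therefore dense in every closed fiber of $Y$ over $A$.

By smoothness, a point of $\mathcal P(A/gA)$ lifts to some $P_0\in\mathcal P(A/g^NA)$. Apply Lemma 3 with $b=g^N$ and $y_0=(\delta,P_0)$. We obtain $A'$, an element $f\in g^NA$, and a point
$$y=(z,P')\in Z(A')\times\mathcal P(A').$$
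Here $z\equiv\delta$ modulo $g^N$, and $P'$ is opposite to $z^*\widetilde Q$ over $A'_f$.

*Step 4: patching.* If $f=0$, then $A'=A$ by Lemma 3(a), and $P'$ is the required point.

Otherwise $f$ and $g$ are nonzerodivisors in $A$, and by flatness also in $A'$. Both lie in the Jacobson radical of $A'$. By the choice of $N$, the element $\gamma=\varphi(z)$ is defined and lies in $G(A')$. Over $A'_g$ we have
$$z^*\widetilde Q=\gamma\,Q_a\,\gamma^{-1}.$$
Hence $\gamma^{-1}P'\gamma\in\mathcal P(A')$ is opposite to $Q_a$ over $A'_f$. Since $g$ divides $f$, both $P_a$ and $Q_a$ are defined over $A_f$. Lemma 2 now gives $\mathcal P(A)\neq\emptyset$. ∎

## 6. Proof of Theorem B

**Proposition 5.** *Let $X$ be a smooth affine scheme over a Noetherian ring $\Lambda$, and let $U\subset X$ be an open that is dense in every fiber. Let $\mathcal P$ be a flag scheme over $X$ with $\mathcal P(U)\ne\emptyset$. Then $\mathcal P(\mathcal O_{X,S})\neq\emptyset$ for every nonempty finite set $S\subset X$.*

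*Proof.* First, $\mathcal P(k(x))\neq\emptyset$ for every $x\in X$. Indeed, the local ring at $x$ of the fiber through $x$ is regular, and $\mathcal P$ has a point over its fraction field. Applying the valuative criterion successively along a regular system of parameters gives a point over $k(x)$.

We use induction on
$$d(S)=\max\{\dim\mathcal O_{X,s}: s\in S\setminus U\},$$
with $d(S)=-1$ if $S\subset U$. In the latter case $\operatorname{Spec}\mathcal O_{X,S}$ maps into $U$, and there is nothing to prove.

Let $d(S)\geq0$, put $R=\mathcal O_{X,S}$, and suppose that $\mathcal P(R)=\emptyset$. Choose an ideal $I\subset R$ that is maximal among those with $\mathcal P(R/I)=\emptyset$. It is a proper ideal. It is radical, because $\mathcal P$ is smooth.

The ideal $I$ is prime. Otherwise $I=I_1\cap I_2$ with $I_1,I_2$ strictly larger than $I$, and both sets $\mathcal P(R/I_j)$ are nonempty. By (F3), we can choose points in them that agree modulo $I_1+I_2$. These glue to a point over
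$$R/I=R/I_1\times_{R/(I_1+I_2)}R/I_2,$$
which is a contradiction.

By the first paragraph, $I$ is not a maximal ideal. So it corresponds to a point $w\in X$ that is a proper generization of some $s\in S$. If $w\notin U$, then $s\notin U$, and hence $\dim\mathcal O_{X,w}<d(S)$.

Let $S'$ consist of $w$ and all generic points of the fibers $X_\lambda$ that meet $S$. These generic points lie in $U$, so $d(S')<d(S)$. By induction and spreading out, there is a $g\in\mathcal O(X)$ with
$$S'\subset X_g\qquad\text{and}\qquad\mathcal P(X_g)\neq\emptyset .$$

The image of $g$ in the domain $A=R/I$ is nonzero, so $\mathcal P(A/gA)\ne\emptyset$ by the maximality of $I$. The closed points of $\operatorname{Spec}A$ lie in $S$, so the density hypothesis of Proposition 4 holds. That proposition gives $\mathcal P(A)\neq\emptyset$, a contradiction. ∎

*Proof of Theorem B.* The group, the type, the element $g$ and the point over $R_g$ are finitely presented data. They descend to a smooth $\Lambda$-algebra, and then to a smooth algebra $C$ over a finitely generated subring $\Lambda_0\subset\Lambda$, with a $\Lambda_0$-algebra map $C\to R$. Put $X=\operatorname{Spec}C$, and let $S\subset X$ be the image of the set of closed points of $\operatorname{Spec}R$.

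Let $W$ be the set of $x\in X$ such that $g$ is nonzero in the local ring at $x$ of the fiber through $x$. The hypothesis on $g$ gives $S\subset W$.

The local rings of the fibers are domains. So $X\setminus W$ consists of the points of $V(g)$ at which $V(g)$ and $X$ have the same fiber dimension. This set is closed, by upper semicontinuity of fiber dimension [EGA, IV, 13.1.3] and local constancy of the relative dimension of $X$.

Replace $X$ by an affine open neighborhood of $S$ inside $W$. Then $X_g$ is dense in every fiber, and Proposition 5 gives a point over $\mathcal O_{X,S}$. The map $C\to R$ factors through this ring. ∎

## 7. Proof of Theorem A

We first treat dimension two. We deform a rational section until it is defined at the generic points of the closed fibers, much as one deforms free rational curves, and then apply Theorem B.

**Proposition 6.** *Let $A$ be an excellent regular semilocal domain of dimension $\le2$, and let $\mathcal P$ be a flag scheme of a reductive $A$-group $G$. If $\mathcal P(\operatorname{Frac}A)\neq\emptyset$, then $\mathcal P(A)\ne\emptyset$.*

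*Proof. Step 1: resolving the section.* The rational section is defined outside finitely many closed points of height two. By elimination of indeterminacy on regular surfaces [SP, Tag 0AHH], there are a sequence
$$X_n\to\dots\to X_0=\operatorname{Spec}A$$
of blow-ups at closed points with two-dimensional regular local rings, and an $A$-morphism $\sigma\colon X_n\to\mathcal P$.

For such a sequence, $H^1(X_n,\mathcal O)=0$. The fibers of $X_n\to X_0$ have dimension at most one, so $H^2$ vanishes on coherent sheaves on $X_n$. The tangent bundle $T_{\mathcal P/A}$ is a quotient of $\operatorname{Lie}(G)\otimes_A\mathcal O_{\mathcal P}$. It follows that
$$H^1(X_n,\sigma^*T_{\mathcal P/A})=0.\tag{$*$}$$

*Step 2: deforming the blow-ups.* Put $B=A[[T]]$. Let $\Sigma$ be the finite set of primes $\mathfrak mB$, where $\mathfrak m$ runs over the maximal ideals of $A$. We construct regular integral projective $B$-schemes $Y_i$ such that $Y_i\otimes_BB/TB\cong X_i$ and $Y_i\to\operatorname{Spec}B$ is an isomorphism over a neighborhood of $\Sigma$.

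Start with $Y_0=\operatorname{Spec}B$. Given $Y_i$, let $x\in X_i$ be the center of the next blow-up. Choose a regular system of parameters $u,v,T$ of $\mathcal O_{Y_i,x}$. The primes $(u-T^j,v)$, for $j\geq1$, are pairwise distinct, and only finitely many points of $Y_i$ lie over $\Sigma$. Choose $j$ such that the corresponding point $\xi\in Y_i$ does not lie over $\Sigma$. Let $C$ be the reduced closure of $\xi$.

The scheme $C$ is integral and proper over the $T$-adically complete ring $B$. By the theorem on formal functions, $C\cap X_i$ is connected. It contains $x$ as an isolated point, so it equals $\{x\}$. Every closed point of $C$ lies in $X_i$, because $T$ is in the Jacobson radical of $B$. Therefore
$$C=\operatorname{Spec}\mathcal O_{Y_i,x}/(u-T^j,v)=\{\xi,x\}.$$
Thus $C$ is regular, and its image in $\operatorname{Spec}B$ is a closed set containing no point of $\Sigma$.

Let $Y_{i+1}$ be the blow-up of $Y_i$ along $C$. The sequence $u-T^j,v$ is regular and stays regular modulo $T$. Hence $Y_{i+1}\otimes_BB/TB$ is the blow-up of $X_i$ at $x$, as required.

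*Step 3: deforming the section.* The ideal of $Y_n\otimes_B B/T^m$ in $Y_n\otimes_B B/T^{m+1}$ is isomorphic to $\mathcal O_{X_n}$. By $(*)$ and the smoothness of $\mathcal P$, the morphism $\sigma$ lifts successively to all these thickenings. By Grothendieck's algebraization theorem [EGA, III, 5.4.1], the lifts come from a $B$-morphism $Y_n\to\mathcal P_B$. So $\mathcal P(B_g)\neq\emptyset$ for some $g\in B$ lying in none of the primes $\mathfrak mB$.

Since $A[T]$ is excellent, $A[T]\to B$ is regular [EGA, IV, 7.8.3(v)], and hence so is $A\to B$. The maximal ideals of $B$ are the $(\mathfrak m,T)$. By (F6), Theorem B applies to $A\to B$ and $g$, and gives $\mathcal P(B)\neq\emptyset$. Setting $T=0$ gives an $A$-point. ∎

*Proof of Theorem A.* Let $\mathfrak m$ be a maximal ideal of $R$, lying over $\lambda\subset\Lambda$. The ring $R_{\mathfrak m}/\lambda R_{\mathfrak m}$ is regular local, so $\mathfrak p_{\mathfrak m}=R\cap\lambda R_{\mathfrak m}$ is prime. By flatness, its height equals that of $\lambda$.

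Let $A$ be the semilocalization of $R$ at the primes $\mathfrak p_{\mathfrak m}$. It is a regular semilocal domain with fraction field $K$, and $\dim A\le\dim\Lambda$. We have $\mathcal P(A)\neq\emptyset$: in case (1) by the valuative criterion of properness, and in case (2) by Proposition 6.

Spreading out gives $\mathcal P(R_g)\ne\emptyset$ for some $g$ lying in no $\mathfrak p_{\mathfrak m}$. By (F6) and Theorem B, $\mathcal P(R)\neq\emptyset$. ∎

## 8. Consequences

**Corollary 7.** *Let $R$ and $K$ be as in Theorem A, and let $G$ be a reductive $R$-group.*

- *(a) Every parabolic subgroup of $G_K$ is $G(K)$-conjugate to the generic fiber of a parabolic subgroup of $G$. A minimal parabolic subgroup of $G$ stays minimal over $K$. Thus $G$ and $G_K$ have the same Tits index.*
- *(b) Let $q$ be a quadratic form on $R^n$, $n\geq3$, whose projective quadric is smooth of relative dimension $n-2$. If $q_K$ is isotropic, then $q$ has a unimodular isotropic vector. Here $2$ need not be invertible.*
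- *(c) Let $L$ be a Levi subgroup of a parabolic subgroup $P\subset G$. Every generically trivial $G$-torsor is induced from a generically trivial $L$-torsor. In particular, if $G$ is quasi-split, every generically trivial $G$-torsor is trivial.*

*Proof.* (a) A type over $K$ extends to $R$, because the scheme of types is finite étale and $R$ is normal. The first claim then follows from Theorem A and from (F3) over $K$. The parabolic subgroups contained in a given one correspond to the parabolic subgroups of its Levi subgroup [SGA3, XXVI, 1.20]. So the second claim follows from the first, applied to a Levi subgroup of the minimal parabolic subgroup.

(b) The quadric is a flag scheme of $\mathrm{SO}(q)$, and line bundles over $R$ are trivial.

(c) If $E$ is generically trivial, the flag scheme $E/P$ has a $K$-point, hence an $R$-point. So $E$ reduces to $P$, and then to $L$ [SGA3, XXVI, 2.3]. The resulting $L$-torsor is generically trivial, because $H^1(K,L)\to H^1(K,G)$ is injective [SGA3, XXVI, 5.10]. If $G$ is quasi-split, we can take $L$ to be a torus. Generically trivial torsors under tori over regular semilocal rings are trivial [CTS, Theorem 4.1]. ∎

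Part (b) includes mixed characteristic $(0,2)$, which is excluded in [PG] and [Tu]. In case (1) of Theorem A, part (c) already follows from [Li]. In case (2), it gives the quasi-split Grothendieck–Serre conjecture for a class of ramified rings of arbitrary dimension; compare [Gu] for two-dimensional local rings.
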